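# Archipelagoes with Many Islands in Families of Lorenz Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a family of contracting Lorenz maps with negative Schwarzian derivative and non-zero boundary degree, every archipelago contains a full island and the number of full islands in an archipelago is unbounded. Every such family also contains a map with a wandering interval but no Cherry attractor.

## 1. Introduction

The purpose of this paper is to decide whether a universal family of Lorenz maps can display each combinatorial type only once. Martens and de Melo [MM] proved that monotone families are full, and that each of their archipelagoes contains a full island. They conjectured that in some monotone family every archipelago is a single island, and that in generic families the number of islands per archipelago is bounded. We extend their theorem to families that are not monotone, and show that both conjectures fail for every exponent $\rho>1$.

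**Definition 1.1.** A *Lorenz map* $f$ on $[p,q]$, $p<0<q$, is a pair of continuous, strictly increasing maps $f_-:[p,0]\to[p,q]$ and $f_+:[0,q]\to[p,q]$ fixing $p$ and $q$. It is *non-trivial* if $f_+(0)\le0\le f_-(0)$. It is *simple* if it has no homterval, that is, no interval on which all iterates are continuous.

Fix $\rho>1$. Let $\mathcal S$ be the space of non-trivial Lorenz maps such that

1. $f_\pm(x)=\tilde f_\pm(|x|^\rho)$, where $\tilde f_\pm$ are $C^3$ diffeomorphisms;
2. $f$ has negative Schwarzian derivative;
3. $Df(p)>1$ and $Df(q)>1$.

The topology is convergence of $p$, $q$ and, in the $C^3$ sense, of the rescaled $\tilde f_\pm$. The critical values define a map
$$\Pi=(\pi_1,\pi_2):\mathcal S\to V=[0,1]^2,\qquad \Pi(f)=\big(f_-(0)/q,\ f_+(0)/p\big).$$

**Definition 1.2.** Let $\Lambda\subset\mathbb R^2$ be a closed topological disk. A continuous family $\Lambda\ni z\mapsto f_z\in\mathcal S$ is *spanning* if $z\mapsto\Pi(f_z)$ maps $\partial\Lambda$ to $\partial V$ with non-zero degree.

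This boundary condition comes from [MM, Proposition 4.1]. For a monotone family in the sense of [MM], the map $z\mapsto \Pi(f_z)$ is a homeomorphism onto $V$. So every monotone family with exponent $\rho>1$ is spanning. An example is
$$f_-(x)=s-(1+s)x^2,\qquad f_+(x)=t-1+(2-t)x^2,\qquad (s,t)\in[0,1]^2.$$

**Definition 1.3.** A *renormalization* of $f$ is a first return map to an interval $(p',q')\ni0$, with $p<p'$ and $q'<q$, which is a non-trivial Lorenz map. Its type $\tau=(\alpha,\beta)$ is the pair of words in $L,R$ followed by $(p',0)$ and $(0,q')$ until they return. The *archipelago* $A_\tau$ of a family is the set of parameters having a renormalization of type $\tau$. An *island* is a component of the interior of $A_\tau$.

A family is *full* if the kneading invariants of every simple Lorenz map occur in it. An island is *full* if the renormalizations over its closure form a full family.

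Fullness as defined in [MM] follows from this, because a $C^2$ Lorenz map is reduced there to a simple one by collapsing homtervals [MM, Lemma 6.2].

**Theorem 1.4.** *Consider any spanning family and any type $\tau$.*

1. *The family is full, and $A_\tau$ contains a full island.*
2. *For every $m$ there is an archipelago inside $A_\tau$ which contains at least $m$ full islands.*
3. *There is an infinitely renormalizable combinatorial type whose set of parameters lies in $A_\tau$ and has uncountably many connected components.*

The models of [MM] are universal only after homtervals have been collapsed. The next theorem shows that this cannot be improved to conjugacy, even for expanding maps.

**Theorem 1.5.** *Let $\mathcal K\subset\mathcal S$ be compact. There is an expanding piecewise linear Lorenz map $\hat f$ such that every $g\in\mathcal K$ with the kneading invariants of $\hat f$ has a wandering interval, and has a fixed point as its critical value $g_+(0)$.*

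*Consequently every spanning family contains a map with a wandering interval and no Cherry attractor. It also misses the topological conjugacy class of some simple map.*

For the consequence, apply Theorem 1.4(1), and note that a Cherry attractor forces the orbit of $0_+$ to be infinite.

Earlier results pointed the other way. Martens and Winckler [MW1] proved uniqueness of islands, in suitable families, for types $(LR^i,RL^j)$ with long return times. Levin, Shen and van Strien [LSS] proved transversality for piecewise affine Lorenz maps and for a family with a flat critical point. Full families of generalized interval exchanges are constructed in [MP].

Wandering intervals were excluded for certain infinitely renormalizable Lorenz maps in [MW1], [MW2], under growth conditions along the critical orbits in [CD], and for asymmetric unimodal maps in [OS]. The general Lorenz case is stated as open in [W], and the classification of attractors in [B] has to allow for it.

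Both of our constructions exploit very different scales on the two sides of $0$. That renormalization produces such degenerate geometry was observed in [MW2].

For Theorem 1.4 we follow the parameters at which $0_-$ lands on a certain periodic point. The orbit of $0_+$ lands exponentially close to that point, so its escape time is governed by the multiplier. The multiplier falls from large to bounded values in the direction in which the escape time would have to decrease. This reverses the orientation of part of an archipelago.

For Theorem 1.5 we build infinitely many branches adjacent to $0_-$, each acting essentially as $x\mapsto-|x|^\rho$ on its own range of scales.

### Remarks

Theorem 1.4 disproves Conjecture 1.17 of [MM] for every $\rho>1$; this is the range covered by their existence proof, which needs $Df(0_\pm)=0$. Theorem 1.4(2) persists under perturbation (Remark 6.2), so Conjecture 1.18 fails for families of fixed exponent. Theorem 1.5 disproves Conjecture 1.14. The numbering is that of the arXiv version. We do not treat families whose exponent varies with the parameter.

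### Notation

Sequences in $L<R$ are ordered lexicographically, and $\sigma$ is the shift. For a word $u$, the *branch* $f_u$ is the corresponding composition of $f_-$ and $f_+$, on the closed interval where it is defined. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

Two facts on diffeomorphisms with negative Schwarzian derivative are used [MS]. By the Minimum Principle, the derivative has no interior minimum. By the Koebe Principle, the distortion on the preimage of an interval $I$ is bounded if the image contains a definite scaled neighborhood of $I$, and it tends to $1$ as the scale tends to infinity.

## 2. Kneading Invariants and Types of Renormalization

Each point has two itineraries. For $\iota_-(x)$ the point $0$ counts as $L$ and is mapped by $f_-$. For $\iota_+(x)$ it counts as $R$ and is mapped by $f_+$. They agree if the orbit avoids $0$. The kneading invariants are $K_\pm=\iota_\pm(0)$. The following facts are standard, compare [HS].

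- **(I1)** If $x<y$ then $\iota_-(x)\le\iota_+(x)\le\iota_-(y)$.
- **(I2)** The conditions $\iota_-(x)>\omega$ and $\iota_+(x)<\omega$ are open in $(f,x)$.
- **(I3)** If no $\sigma^j\omega$, $j\ge0$, lies in $[K_-,K_+]$, then the points with itinerary $\omega$ form a non-empty compact interval, possibly a point.

For (I3), connectedness and (I2) give $x$ with $\iota_-(x)\le\omega\le\iota_+(x)$, and the orbit of such an $x$ cannot hit $0$.

For $f\in\mathcal S$ the Minimum Principle gives
$$f_-(x)>x\ \text{ on }(p,0),\qquad f_+(x)<x\ \text{ on }(0,q).\tag{2.1}$$

A *type* is a pair of words $\alpha=L\ldots$ and $\beta=R\ldots$, each containing both letters, with the following property.

**(T)** If a shift of an infinite concatenation of copies of $\alpha$ and $\beta$ does not start at the beginning of a copy, then it does not lie in the open interval $(\alpha^\infty,\beta^\infty)$.

The words of any renormalization satisfy (T), because the branches of the first entry map to $(p',q')$ are onto. If $\tau=(\alpha,\beta)$, let $\tau*\tau'$ be obtained from $\tau'$ by the substitution $L\mapsto\alpha$, $R\mapsto\beta$.

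**Lemma 2.1.** *A product of types is a type. The pairs $(LR^j,RL^j)$ for $j\ge1$, and $(LRL^k,RL^n)$ and $(LR^n,RLR^k)$ for $n\ge k+2$, are types.*

*Proof.* Substitution preserves order and has its image in $[\alpha^\infty,\beta^\infty]$. This gives the first claim.

For the first pair, a shift as in (T) which begins with $R$ is at least $R\alpha^\infty\ge\beta^\infty$, and the other case is symmetric. For the second pair, such a shift is either at least $RL^k\alpha^\infty>\beta^\infty$ or at most $L\beta^\infty<\alpha^\infty$. The third pair is the mirror image of the second. □ (Lemma 2.1)

We will use two kinds of *windows* $\omega^0_-\le\omega^1_-<\omega^1_+\le\omega^0_+$. The window of a type is
$$\omega_-^0=\alpha^\infty,\quad \omega^1_-=\alpha\beta^\infty,\quad\omega^1_+=\beta\alpha^\infty,\quad\omega^0_+=\beta^\infty.$$
The window of a simple map $\hat f$ is $\omega^0_\pm=\omega^1_\pm=K_\pm(\hat f)$. Both kinds have the following property and its mirror image.

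**(W)** A shift of $\omega^1_-$ which begins with $L$ is $\le\omega^1_-$. One which begins with $R$ is $\ge\omega^0_+$ and $>\omega^1_+$.

A window defines four subsets of $\mathcal S$:
$$\mathcal C_1=\{K_-\le\omega^0_-\},\quad \mathcal C_2=\{K_-\ge\omega^1_-\},\quad \mathcal C_3=\{K_+\ge\omega^0_+\},\quad \mathcal C_4=\{K_+\le\omega^1_+\}.$$
Let $V_1,\dots,V_4$ be the sides $\pi_1=0$, $\pi_1=1$, $\pi_2=0$, $\pi_2=1$ of $V$. On these sides $K_-=L^\infty$, $K_-=LR^\infty$, $K_+=R^\infty$, $K_+=RL^\infty$ respectively. Hence, for every window,
$$\Pi(f)\in V_j\ \Longrightarrow\ f\in\mathcal C_j.\tag{2.2}$$

For a type $\tau$, let $\mathcal W_\tau$ be the complement of $\bigcup\mathcal C_j$. Let $\mathcal A_\tau\subset\mathcal S$ be the set of maps with a renormalization of type $\tau$.

**Lemma 2.2.** *The set $\mathcal A_\tau$ is closed. On it the renormalization $\mathcal R_\tau f$ is unique, belongs to $\mathcal S$, and depends continuously on $f$. Put $\Pi_\tau=\Pi\circ\mathcal R_\tau$. Then $\Pi_\tau(f)\in V_j$ implies $f\in\mathcal C_j$, and $\mathcal W_\tau=\Pi_\tau^{-1}(\operatorname{int}V)$.*

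*Proof.* By [MM, Lemma 3.1], the endpoints of a non-trivial renormalization of a map with negative Schwarzian derivative are hyperbolic repelling. So $\mathcal R_\tau f\in\mathcal S$, and (2.1) gives uniqueness.

Since $Df(0_\pm)=0$, neither endpoint can tend to $0$ along a convergent sequence in $\mathcal A_\tau$. Limits of renormalizations are therefore renormalizations. This gives closedness and continuity.

The kneading invariants of $f$ arise from those of $\mathcal R_\tau f$ by substitution. With (2.1) and (2.2), this proves the remaining claims inside $\mathcal A_\tau$.

It remains to show that $\mathcal W_\tau\subset\mathcal A_\tau$. For $f\in\mathcal W_\tau$, use (I3) to choose the rightmost point $p'$ with itinerary $\alpha^\infty$ and the leftmost point $q'$ with itinerary $\beta^\infty$. They are fixed by $f_\alpha$ and $f_\beta$. The itineraries on $[p',0)$ lie between $\alpha^\infty$ and $\alpha\beta^\infty$. So $f_\alpha$ is defined on $[p',0]$, and $0<f_\alpha(0)<q'$. By (T), the intermediate images miss $(p',q')$. The same holds on the right. □ (Lemma 2.2)

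**Lemma 2.3.** *The sets $\mathcal C_1\cup\mathcal C_4$, $\mathcal C_2\cup\mathcal C_3$ and $\mathcal C_1\cap\mathcal C_3$ are closed. For the window of a type, so is $\mathcal C_2\cap\mathcal C_4$.*

*For the window of a simple map $\hat f$, suppose $f_i\in\mathcal C_2\cap\mathcal C_4$ converge to a map outside this set. Then $K_\pm(f_i)=K_\pm(\hat f)$ for large $i$.*

*Proof.* The sets $\mathcal C_1$ and $\mathcal C_3$ are closed by (I2). By symmetry it suffices to study a sequence $f_i\in\mathcal C_2$ with limit $f\notin\mathcal C_2$.

The orbit of $0_-$ under $f$ must hit $0$ no later than the first place where $K_-(f)$ and $\omega^1_-$ differ. So $K_-(f)=u^\infty$, $f_u(0)=0$ and $\omega_-^1=u\xi$ for a shortest word $u$. If $\xi$ began with $L$, then (W) would give $\omega^1_-\le u\omega_-^1$, hence $\omega^1_-\le u^\infty$, which is false. Thus $\xi$ begins with $R$. The points $x_i=(f_i)_u(0)$ satisfy
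$$0<x_i\to0,\qquad \iota_-(x_i)\ge\xi\ge\omega^0_+ .$$
By (I2), $f\in\mathcal C_3$. This proves that $\mathcal C_2\cup\mathcal C_3$ is closed. From now on assume also that $f_i\in\mathcal C_4$.

*Case I: the window of a type.* By (I3) and (T), both $(\beta\alpha)^\infty$ and $\beta^\infty$ are itineraries for $f_i$. So $(f_i)_\beta$ has a fixed point in $(0,x_i]$, and takes a negative value at a smaller positive point. Its derivative then exceeds $1$ somewhere in $(0,x_i]$. This is impossible for large $i$.

*Case II: the window of a simple map.* Write $\omega_\pm=K_\pm(\hat f)$. We have $K_+(f_i)\le\omega_+<\xi\le\iota_-(x_i)$, so $(0,x_i)$ is cut within a bounded time. Hence $f_v(0)=0$ for a shortest initial word $v$ of $K_+(f)$.

For small $\varepsilon$ and large $i$, the branches $F=(f_i)_u$ and $G=(f_i)_v$ map $[-\varepsilon,0]$ and $[0,\varepsilon]$ into $(-\varepsilon,\varepsilon)$, with derivative below $1/2$. We have $G(0)<0$, since otherwise the itinerary would be constant on $(0,x_i]$. By contraction, $G(F(0))<F(G(0))$. Therefore
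$$K_-(f_i)=uv\zeta,\qquad K_+(f_i)=vu\zeta',\qquad \zeta\le\zeta'.$$

Now $vu\zeta'\le\omega_+<\xi\le v\zeta\le v^\infty$. So $\xi=v\eta$ with $\eta\le\zeta$, and $\omega_+=v\eta_1$ with $\eta_1\ge u\zeta'$. Since $\omega_+<v^\infty$, property (W) shows that $\eta_1$ begins with $L$ and is at most $\omega_-$. Hence $\eta_1=u\eta'$ with $\eta'\ge\zeta'$. We obtain
$$\omega_-=uv\eta,\qquad\omega_+=vu\eta',\qquad \eta\le\zeta\le\zeta'\le\eta'.$$

Suppose $\eta<\eta'$. Then $\hat f_v(\hat f_u(0))\le\hat f_u(\hat f_v(0))$. If this inequality is strict, the pair $(\hat f_u,\hat f_v)$ is an injection of $[\hat f_v(0),\hat f_u(0)]$ into itself which omits an interval. The images of that interval are disjoint, so it contains a homterval. If equality holds, the pair is a circle homeomorphism, and $0$ is periodic for it because $\eta\ne\eta'$. Again there is a homterval. So $\eta=\eta'$, and $K_\pm(f_i)=\omega_\pm$. □ (Lemma 2.3)

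## 3. The Degree of an Archipelago

The argument in this section is a variant of the Poincaré–Miranda theorem. Given a family and a window, call a map $\Psi$ from a set of parameters to $\partial V$ *adapted* if $\Psi(z)\in V_j$ implies $f_z\in\mathcal C_j$. Write $W_\tau=\{z:f_z\in\mathcal W_\tau\}$. All degrees are Brouwer degrees over the center of $V$.

**Lemma 3.1.** *Let $\Omega\subset\mathbb R^2$ be open and bounded, with a continuous family in $\mathcal S$ over $\overline\Omega$. Let $\Psi:\overline\Omega\to V$ be continuous, and suppose that it maps $\partial\Omega$ to $\partial V$ and is adapted there.*

1. *For the window of a type, $\deg(\Pi_\tau,\Omega\cap W_\tau)=\deg(\Psi,\Omega)$.*
2. *For the window of a simple map $\hat f$, if $\deg(\Psi,\Omega)\ne0$ then $K_\pm(\hat f)$ occur in the family.*

*Proof.* In case (1) let $X=\mathcal S\setminus\mathcal W_\tau$. In case (2) let $X$ be the image of the family, and suppose that $K_\pm(\hat f)$ do not occur.

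By Lemma 2.3, $X$ is covered by the closed sets $\mathcal C_1\cup\mathcal C_4$ and $\mathcal C_2\cup\mathcal C_3$. Their intersection in $X$ is the disjoint union of the relatively closed sets $\mathcal C_1\cap\mathcal C_3$ and $\mathcal C_2\cap\mathcal C_4$. Let $\chi$ equal $(0,0)$ on the former and $(1,1)$ on the latter. Extend it by Tietze's theorem to $\chi:X\to\partial V$, sending $\mathcal C_1\cup\mathcal C_4$ into the arc $V_1\cup V_4$ and $\mathcal C_2\cup\mathcal C_3$ into the arc $V_2\cup V_3$.

An adapted map is nowhere antipodal to $\chi$. So the linear homotopy between them avoids the center of $V$. In case (2) this gives $\deg(\Psi,\Omega)=\deg(\chi,\Omega)=0$, a contradiction.

In case (1), extend $\chi$ continuously over $\Omega\cap W_\tau$ with values in $V$. By Lemma 2.2, $\Pi_\tau$ is adapted on the boundary of this set. Homotopy and excision give
$$\deg(\Psi,\Omega)=\deg(\chi,\Omega)=\deg(\chi,\Omega\cap W_\tau)=\deg(\Pi_\tau,\Omega\cap W_\tau).$$
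□ (Lemma 3.1)

Fix a spanning family. A *piece* of $A_\tau$ is a relatively open and closed subset $E$. Its degree is $\deg E=\deg(\Pi_\tau,E\cap W_\tau)$. This is additive, and an island which meets a piece is contained in it.

**Proposition 3.2.**

1. *The family is full, and $\deg A_\tau\neq0$.*
2. *If $E$ is a piece of $A_\tau$, then $E\cap A_{\tau*\tau'}$ is a piece of $A_{\tau*\tau'}$ with the same degree.*
3. *Every piece of non-zero degree contains a full island.*

*Proof.* For (1), apply Lemma 3.1 to $\Pi$ on $\operatorname{int}\Lambda$, using (2.2).

For (2), the window of $\tau*\tau'$ lies strictly inside that of $\tau$. So $A_{\tau*\tau'}\subset W_\tau$, and $\Pi_\tau$ is adapted to the smaller window on $\partial(E\cap W_\tau)$. Apply Lemma 3.1(1).

For (3), some component $\Omega$ of $E\cap W_\tau$ has non-zero degree. By (2.2), Lemma 3.1(2) applies to the family of renormalizations over $\overline\Omega$. So the island containing $\Omega$ is full. □ (Proposition 3.2)

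This proves Theorem 1.4(1).

## 4. Long Passages through the Left Branch

Let $\mathcal K\subset\mathcal S$ be compact, and rescale its maps so that $p=-1$. Constants depend only on $\mathcal K$ and $\rho$. For $g\in\mathcal K$ write
$$\phi=g_-,\quad\psi=g_+,\quad a=\phi(0),\quad h=\log\frac1a,\quad\mu=D\phi(-1),\quad\gamma=\frac{\log\rho}{\log\mu}.$$

**Lemma 4.1.** *There is $\delta>0$ such that the following holds when $a>0$ is small and $x_0\in(-1,-1/2]$. If $\phi^j(x_0)\in[-\delta,a/2]$ and $y=a-\phi^j(x_0)$, then*
$$\log\frac1y\asymp\rho^j(1+x_0)^\gamma,\qquad D\phi^j(x_0)\asymp\frac{y\log(1/y)}{1+x_0}.\tag{4.1}$$
*If an itinerary of $x_0$ begins with $L^jR$, then*
$$h\asymp\rho^j(1+x_0)^\gamma.\tag{4.2}$$

*Proof.* Put $x_i=\phi^i(x_0)$ and $y_i=a-x_i$. Let $l$ be the first index with $x_l\ge-\delta$. For small $a$ we have $|x_l|\asymp1$. By (2.1), the orbit spends a bounded time in $[-1+\delta,-\delta]$. Distortion is bounded near the hyperbolic point $-1$. Hence
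$$D\phi^l(x_0)\asymp\mu^l\asymp(1+x_0)^{-1},\qquad\rho^l\asymp(1+x_0)^{-\gamma}.$$

For $l\le i<j$ we have $|x_i|^\rho\asymp y_{i+1}\ge a/2$. So $|x_i|\gtrsim a^{1/\rho}$ and $y_{i+1}\asymp y_i^\rho$, with constants independent of $\delta$. If $\delta$ is small, it follows that $y_{i+1}\le y_i/2$ and $\log(1/y_j)\asymp\rho^{j-l}$. Moreover $D\phi(x_i)=\rho\,y_{i+1}|x_i|^{-1}e^{O(|x_i|^\rho)}$, so
$$D\phi^{j-l}(x_l)=\rho^{j-l}\,\frac{y_j}{y_l}\prod_{i=l}^{j-1}\Big(1+\frac a{|x_i|}\Big)e^{O(|x_i|^\rho)}.$$
The product is $\asymp1$ by geometric decay. This proves (4.1).

For (4.2), apply (4.1) at time $j-1$, when $a\le y_{j-1}\lesssim a^{1/\rho}$. □ (Lemma 4.1)

By (2.1) and compactness, if $K_-(g)$ begins with $LRL^k$ and $k$ is large, then $a$ is small.

## 5. A Multiplier that Decreases

Keep the notation of Section 4, and put
$$\kappa=1-\frac1\rho,\qquad\theta=\frac{2-\kappa/2}{\gamma}+\kappa-2 .$$
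If $\mu=\rho$, then $\theta=\kappa/2$. In this section we assume that
$$\kappa/3\le\theta\le2\kappa/3\quad\text{for all $g\in\mathcal K$ with $a$ small enough.}\tag{5.1}$$

For large $k$ define
$$n=\big\lfloor\rho k-\rho(2+\kappa/2)\log_\rho k\big\rfloor,\qquad\alpha=LRL^k,\qquad\beta=RL^n.$$
By Lemma 2.1, $\tau_k=(\alpha\beta,\beta\alpha)=(\alpha,\beta)*(LR,RL)$ is a type.

For $g\in\mathcal K\cap\mathcal A_{\tau_k}$ let
$$F=\phi^k\circ\psi\circ\phi,\qquad G=\phi^n\circ\psi,\qquad H=F\circ G.$$
The renormalization $\hat g$ is the pair $(G\circ F,H)$ on an interval $[p_*,q_*]$. The points $p_*$ and $G(q_*)$ are repelling fixed points of $G\circ F$, so they coincide by the Minimum Principle. Put
$$b=F(0)\ge q_*,\qquad w(x)=1+\psi(x),\qquad T=\frac{k\,b^\rho}{w(b)},\qquad T_1=k^{1/4},\qquad T_2=k^{3/4}.$$
Thus $T$ is a continuous function on $\mathcal K\cap\mathcal A_{\tau_k}$.

**Proposition 5.1.** *For every large $k$ there is $N\ge1$ such that the following holds whenever $\pi_1(\hat g)=1$, that is, $G(b)=q_*$.*

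1. *If $T\ge T_1$ then $\pi_2(\hat g)>0$. If $T\le T_2$ then $\pi_2(\hat g)<1$.*
2. *If $T=T_1$ then $K_+(\hat g)<RLR^NL^\infty$.*
3. *If $T=T_2$ then $K_+(\hat g)$ begins with $RLR^{N+2}$, and the orbit of $0_+$ does not hit $0$ during these steps.*

*Proof.* **Step 1: the scales.** The points $\psi(a)$ and $\psi(b)$ have itineraries beginning with $L^kR$ and $L^nR$, and $a$ is small.

We have $\psi(a)\le-1/2$. Otherwise, since $0\le\psi(a)-\psi(b)\lesssim a^\rho$ and $\phi(x)\ge x+a$ on $[-3/4,0]$, we would get $\phi(\psi(b))\ge\psi(a)$. This would force $n\le k+1$.

Now (4.2) gives $w(a)^\gamma\asymp h\rho^{-k}$ and $w(b)^\gamma\asymp h\rho^{-n}$. So $w(b)/w(a)\to0$ as $k\to\infty$. It follows that $w(a)\asymp a^\rho$ and $h\asymp k$. In particular $k^{O(1)}$ and $e^{O(T_2)}$ are $a^{o(1)}$.

The choice of $n$ gives $w(b)^{1/\rho}\asymp k^{(2-\kappa/2)/\gamma}a^\rho$. Also $T\lesssim k$, because $b^\rho\lesssim w(b)$. Hence
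$$b\asymp T^{1/\rho}k^{1+\theta}a^\rho\lesssim k^3a^\rho,\qquad \Xi:=\frac b{kTa^\rho}\asymp k^\theta\,T^{-\kappa}.\tag{5.2}$$

**Step 2: the branches.** For $x\in[0,b]$ put
$$t(x)=\log\frac{a-G(x)}{a-q_*},\qquad\ell(x)=T\,\frac{b-x}b.$$
Suppose $\ell(x)\le T_2$. Then $w(b)-w(x)\asymp w(b)\ell(x)/k$, so $w(x)\asymp w(b)$. As long as $t(x)\le h/2$, formula (4.1) gives $-Dt(x)\asymp kx^{\rho-1}/w(b)$. Integrating from $t(b)=0$, we get
$$t(x)\asymp\ell(x),\qquad DG(x)\asymp a\,e^{t(x)}\,\frac Tb\Big(\frac xb\Big)^{\rho-1}.\tag{5.3}$$
Since $T_2=o(h)$, the proviso holds throughout.

Next let $y\in[G(0),0]$ with $|y|\le ae^{O(T_2)}$. Then $\phi(y)\asymp a$ and $w(\phi(y))\asymp a^\rho$. As long as $F(y)\ge-a$, formula (4.1) gives
$$DF(y)\asymp k|y|^{\rho-1},\qquad b-F(y)\asymp k|y|^\rho.\tag{5.4}$$
Since $k|y|^\rho=o(a)$, this proviso also holds throughout.

If $\ell(x)=T_1/2$, then $G(x)\le-ae^{cT_1}$ for a constant $c>0$. So $b-H(x)>b$, by (5.2) and (5.4). By monotonicity,
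$$H(x)<0\quad\text{whenever }\ell(x)\ge T_1/2.\tag{5.5}$$
For $T\ge T_1$ this gives $\pi_2(\hat g)>0$ and $q_*>b/2$.

**Step 3: the fixed point.** Let $T\le T_2$ and $t_*=t(q_*)$. By (5.3) and (5.4), $t_*\asymp T(b-q_*)/b$ and $b-q_*\asymp k|p_*|^\rho$. Therefore
$$(|p_*|/a)^\rho\asymp\Xi\,t_*.$$
Since $\Xi\gtrsim1/k$ and $t_*\ge\log(1+|p_*|/a)$, we get $|p_*|\ge a\,k^{-O(1)}$. On the other hand, $H(0)\ge-a^{\rho-o(1)}$ by (5.4). So $H(0)>p_*$, which completes the proof of (1).

We also see that $q_*=o(|p_*|)$. Hence $|G(x)|\asymp a(e^{t(x)}-1)$ on $[0,q_*]$, and
$$(e^{t_*}-1)^\rho\asymp\Xi\,t_*,\qquad DH(x)\asymp\Xi^{-1}(e^{t(x)}-1)^{\rho-1}e^{t(x)}\quad\text{for }b/2\le x\le q_*.\tag{5.6}$$

**Step 4: the orbit of $0_+$.** Let $T=T_1$ or $T=T_2$. By (5.2)–(5.4), both $b$ and $-H(0)$ equal $a^{\rho+o(1)}$. So $b-F(H(0))=a^{\rho^2+o(1)}$. Near $b$ we have $DG=a^{1-\rho+o(1)}$. Thus the second $\hat g$-iterate $x_1=G(F(H(0)))$ of $0_+$ satisfies
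$$q_*-x_1=a^{\rho+(\rho-1)^2+o(1)}.\tag{5.7}$$
Consequently $K_+(\hat g)=RLR^mL\ldots$, where $m$ is the time that $x_1$ needs to become negative under $H$.

If $T=T_1$, then $\Xi\gtrsim k^{\kappa/12}$ by (5.1). So (5.6) gives $t_*\gtrsim\log k$, and $DH\gtrsim t_*$ on $[b/2,q_*]$. By (5.5) and (5.7),
$$m=O(k/\log\log k).$$

If $T=T_2$, then $1/k\lesssim\Xi\lesssim k^{-\kappa/12}$. So $t_*\asymp\Xi^{1/(\rho-1)}$ tends to $0$. The number $r=b-q_*\asymp bt_*/T$ is $o(b)$ and equals $a^{\rho+o(1)}$. On $[q_*-r,q_*]$ we have $t(x)\asymp t_*$, hence $DH\asymp1$. By (5.7), the orbit of $x_1$ stays in this interval for at least $2ck$ steps, for a constant $c>0$.

Take $N=\lfloor ck\rfloor$. □ (Proposition 5.1)

## 6. Proof of the Many-Islands Theorem 1.4

**Proposition 6.1.** *Let $E$ be a piece of $A_\tau$ with degree $d\neq0$. There is a type $\tau'$ such that $E\cap A_{\tau*\tau'}$ is the disjoint union of two pieces of degrees $-d$ and $2d$.*

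*Proof.* **Step 1: arranging (5.1).** Let $\mathcal K_0$ be the compact set of $\tau$-renormalizations over $E$. Suppose that $g_j\in\mathcal K_0$ has a renormalization of type $(LR^j,RL^j)$ on $[p_j',q_j']$, and that $g_j\to g$ along a sequence $j\to\infty$.

By (2.1), $g_+(0)<0$ forces $g_-(0)=q$, and $g_-(0)>0$ forces $g_+(0)=p$. The two critical values of $g$ cannot both vanish. Indeed, those of $g_j$ are non-zero, and each is at most a constant times the $\rho$-th power of the other in absolute value. So $g_-(0)=q$ and $g_+(0)=p$. Likewise $g_j(p_j')\to q$, so $p'_j\to0$.

The branch of $g_j$ with word $R^j$ has image $[(g_j)_+(0),q]$. Suppose the left critical value of the renormalization is $0$. By the Koebe Principle, its left branch is then $-|x|^\rho$ followed by a map whose distortion tends to $1$. So its multiplier at $p_j'$ tends to $\rho$.

Fix a large $j$, and put $\tau_1=\tau*(LR^j,RL^j)$. By compactness, the set $\mathcal K$ of $\tau_1$-renormalizations over $E\cap A_{\tau_1}$ satisfies (5.1).

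**Step 2: a reversed rectangle.** Fix a large $k$. Put $\tau_2=\tau_1*\tau_k$ and $E_2=E\cap A_{\tau_2}$. By Proposition 3.2, $\deg E_2=d$. Below, $\pi_1$, $\pi_2$ and $K_\pm$ refer to the $\tau_2$-renormalization.

The conclusions of Proposition 5.1 are open conditions. By compactness of $E_2$, they hold on $\{\pi_1\ge1-\varepsilon\}$ for some $\varepsilon>0$. Define
$$\Omega=\{z\in E_2:\ 1-\varepsilon<\pi_1<1,\ T_1<T<T_2\},\qquad \Psi=(X,Y)=\Big(\frac{\pi_1-1+\varepsilon}\varepsilon,\ \frac{T_2-T}{T_2-T_1}\Big).$$
On $\overline\Omega$ we have $0<\pi_2<1$. So $\Omega$ is an open subset of $W_{\tau_2}$, and $\Psi(\partial\Omega)\subset\partial V$.

On the compact set $\overline\Omega\cap\{X=0\}$, formula (2.1) shows that $K_-$ begins with $LR^iL$ for a bounded $i$. Choose $N'\ge N+2$ larger than this bound, and let
$$(\alpha',\beta')=(LR^{N'},RLR^N).$$
On $\partial\Omega$ we then have
$$\begin{aligned}
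X=0&\ \Rightarrow\ K_-<\alpha'^\infty, &\qquad X=1&\ \Rightarrow\ K_->\alpha'\beta'^\infty,\\
Y=0&\ \Rightarrow\ K_+>\beta'^\infty, & Y=1&\ \Rightarrow\ K_+<\beta'\alpha'^\infty.
\end{aligned}$$
So $\Psi$ is adapted to the window of $\tau_3=\tau_2*(\alpha',\beta')$. As the inequalities are strict, $\partial\Omega$ misses $A_{\tau_3}$. Hence $\Omega\cap A_{\tau_3}$ is a piece. By Lemma 3.1, its degree is $\deg(\Psi,\Omega)$.

To compute this degree, truncate $Y$ to $[0,1]$ and regard $\Psi$ as a map on the closure of $\Omega_0=E_2\cap W_{\tau_2}\cap\{\pi_1>1-\varepsilon\}$. There, by Proposition 5.1(1), $\pi_2=0$ implies $Y=1$, and $\pi_2=1$ implies $Y=0$. The linear homotopy from $\Psi$ to $(X,1-\pi_2)$ therefore keeps $\partial\Omega_0$ in $\partial V$. So $\deg(\Psi,\Omega)=\deg(\Psi,\Omega_0)=-d$.

Since $E\cap A_{\tau_3}$ has degree $d$, the complementary piece has degree $2d$. □ (Proposition 6.1)

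*Proof of Theorem 1.4(2) and (3).* Suppose an archipelago has finitely many disjoint pieces of non-zero degree. Apply Proposition 6.1 to one of them. By Proposition 3.2(2), the others keep their degrees in the new archipelago, so we can split all of them in turn.

Starting from $A_\tau$, we obtain nested archipelagoes. The $m$-th one has $2^m$ disjoint pieces of non-zero degree, and each of these contains two pieces of the next. Proposition 3.2(3) now gives (2).

Every nested sequence of these pieces has non-empty intersection. Different sequences are separated by relatively open and closed sets. All the resulting parameters have the same infinitely renormalizable combinatorics. This gives (3). □ (Theorem 1.4)

**Remark 6.2.** The proof of (2) uses only that $\deg A_\tau\ne0$. By the proof of Lemma 3.1, this degree is the winding number of $z\mapsto\chi(f_z)$ along $\partial\Lambda$. For a spanning family, the maps over $\partial\Lambda$ avoid the closed set $\mathcal A_\tau$. So the winding number is the same for all nearby families in $\mathcal S$, spanning or not. Thus the number of islands is unbounded on a non-empty open set of families.

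## 7. Proof of the Wandering Interval Theorem 1.5

Put $\nu=\sqrt\rho$ and $\varepsilon=(\rho-1)/2$. For a large $k$ define
$$k_i=\lfloor k(\rho^i+\varepsilon\nu^i)\rfloor,\qquad\alpha_0=L,\qquad\alpha_{i+1}=\alpha_i\,R\,L^{k_i}\,\alpha_1\alpha_2\cdots\alpha_i,\qquad\omega=\lim\alpha_i .$$
Each $R$ in $\omega$ is preceded by $L$. Each $R$ inside $\alpha_i$ begins a block $RL^lR$ of $\omega$, with $l\in\{k_j,k_j+1\}$ for some $j<i$. The $R$ which follows the initial $\alpha_i$ begins such a block with $j=i$. In particular, $\omega$ is not eventually periodic.

**Lemma 7.1.** *The pair $(\omega,RL^\infty)$ is the pair of kneading invariants of an expanding piecewise linear Lorenz map $\hat f$.*

*Proof.* We show by induction on $l\ge1$ that $\sigma^l\omega<\omega$ if $\sigma^l\omega$ begins with $L$. The position $l$ lies in one of the segments $RL^{k_i}\alpha_1\cdots\alpha_i$.

If it lies in the run $L^{k_i}$, the shift begins with $LL$ or with $LRL^{k_1}$. Both are smaller than the beginning $LRL^{k_0}R$ of $\omega$.

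Otherwise it lies in a copy of $\alpha_j$, at some offset $l'<l$. This copy is followed by $L$ or by $RL^{k_{j+1}}$, whereas the initial $\alpha_j$ is followed by $RL^{k_j+1}R$. So $\sigma^l\omega<\sigma^{l'}\omega\le\omega$.

It follows that $\sigma\omega$ is strictly larger than all its proper shifts. By Parry's theorem [P], such a sequence, read with $L=0$ and $R=1$, is the expansion of $1$ in some base $B\in(1,2)$. Take the branches $Bx$ and $Bx-1$ on $[0,1/(B-1)]$, with the discontinuity at $1/B$, and translate. □ (Lemma 7.1)

Let $g\in\mathcal K$ have these kneading invariants, and use the notation of Section 4. Then $a$ is small, and $\psi(0)=-1$ by (2.1). Put
$$F_i=g_{\alpha_i}=\Phi_i\circ\phi,\qquad b_i=F_i(0),\qquad d_i=\log D\Phi_i(a),\qquad\lambda=\frac{k\log\mu}\rho\asymp k .$$
Here $b_0=a$ and $d_0=0$.

A point $x\in(0,a]$ has $1+\psi(x)\asymp x^\rho$. Applying (4.2) first to $\psi(a)$ gives $h\asymp k$. Applying it again shows that a point $x\in(0,a]$ with itinerary $RL^lR\ldots$, $l\in\{k_j,k_j+1\}$, satisfies
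$$\log(1/x)=\lambda(\rho^j+\varepsilon\nu^j)+O(\log k).\tag{7.1}$$
This applies to $b_j$.

For $i\ge1$, the image of $\Phi_i$ has left endpoint $-1$, because $\psi(0)=-1$. Its right endpoint is a positive point of the orbit of $0_-$ at a time before $|\alpha_i|$. So that endpoint satisfies (7.1) with some $j<i$.

Fix $\theta_0$ with $(1+\varepsilon)/\rho<\theta_0<1$, and let
$$I_i=\{y:\ |y|\le e^{-\theta_0\lambda\rho^i}\}.$$
For large $k$ we have $b_i\in I_i$, and the image of $\Phi_i$ contains $2I_i$. By the Koebe Principle, every $y\in I_i$ with $y<b_i$ equals $F_i(x)$ for some $x<0$, and
$$b_i-y\asymp e^{d_i}|x|^\rho,\qquad DF_i(x)\asymp\frac{b_i-y}{|x|}.\tag{7.2}$$
The constants do not depend on $i$ or $k$.

**Lemma 7.2.** *There is $M$ such that, for large $k$, we have $|d_i|\le Mi^2\log k$ for all $i\ge0$.*

*Proof.* Assume the bound up to $i$. Follow the orbit from $b_i$ to $b_{i+1}$ by putting
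$$x_1=\phi^{k_i}(\psi(b_i)),\qquad x_{j+1}=F_j(x_j),\qquad y_j=b_{j-1}-x_j .$$
The points $x_1,\dots,x_i$ are negative, and $x_{i+1}=b_{i+1}$. By (7.1), $y_{i+1}\asymp b_i$ and $\log(1/y_{i+1})\ge\lambda\rho^i$. Also $x_{i+1}\in I_i$ if $i\ge1$.

Suppose that $1\le j\le i$ and $x_{j+1}\in I_j$. By (7.2), $|x_j|^\rho\asymp e^{-d_j}y_{j+1}\gtrsim e^{-d_j}b_j$. By (7.1),
$$\log(b_j/b_{j-1}^\rho)\gtrsim k\nu^j,$$
which is much larger than $|d_j|+1$ when $k$ is large in terms of $M$. Hence $|x_j|\ge b_{j-1}$, and so $|x_j|\le y_j\le2|x_j|$. Therefore
$$\log\frac1{y_j}=\frac1\rho\Big(\log\frac1{y_{j+1}}+d_j\Big)+O(1).$$
Descending from $j=i$, we obtain $\log(1/y_j)\ge\lambda\rho^{j-1}-O(Mj^2\log k)$. So $x_j\in I_{j-1}$ when $j\ge2$, and the descent continues to $j=1$.

Since $y_1\ge a/2$, we also get $\log(1/y_1)\asymp k$. The chain rule, (4.1) and (7.2) now give
$$e^{d_{i+1}-d_i}=e^{O(i+1)}\,\frac{y_1\log(1/y_1)}{b_i}\prod_{j=1}^i\frac{y_{j+1}}{|x_j|}=e^{O(i+1)}\,k\,\frac{y_{i+1}}{b_i}\prod_{j=1}^i\frac{y_j}{|x_j|}=e^{O(i+1)}\,k .$$
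So $|d_{i+1}-d_i|\le C(i+1)\log k$, where $C$ does not depend on $M$ once $k$ is large. Take $M=C$. □ (Lemma 7.2)

*Proof of Theorem 1.5.* Fix $\theta_0<\theta_1<\theta_2<1$. For $\vartheta\in\{\theta_1,\theta_2\}$ and $i\ge1$, start with $x_{i+1}=-e^{-\vartheta\lambda\rho^i}$ and pull it back by $F_i,F_{i-1},\dots,F_1$. As long as $x_{j+1}\in I_j$ and $x_{j+1}\le-b_j$, formula (7.2) gives
$$\log\frac1{|x_j|}=\frac1\rho\Big(\log\frac1{|x_{j+1}|}+d_j\Big)+O(1).$$
By Lemma 7.2,
$$\log\frac1{|x_j|}=\vartheta\lambda\rho^{j-1}+O(j^2\log k),$$
uniformly in $i$. For large $k$, the two conditions therefore persist down to $j=1$.

So for every $i$, the domain of $F_i\circ\cdots\circ F_1$ contains the same non-empty open interval
$$J=\{x<0:\ \theta_1\lambda+C\log k<\log(1/|x|)<\theta_2\lambda-C\log k\}.$$
All points of $J$ have the itinerary $\alpha_1\alpha_2\alpha_3\cdots$, which is not eventually periodic. Hence the iterates of $J$ are pairwise disjoint and are not attracted to a periodic orbit. Thus $J$ is a wandering interval, while $g_+(0)=-1$ is a fixed point. □ (Theorem 1.5)
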